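\documentclass[10pt]{article}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Af}{{\mathbb A}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\tG}{\widetilde G}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\begin{document}
\title{The symmetries of the category of motives}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every tensor equivalence between the categories of Nori motives over two uncountable subfields of $\C$ is shown to come from a unique isomorphism of fields. In particular, the only symmetries of the category of complex motives are the automorphisms of $\C$. Every symmetry of the category of mixed Hodge structures of geometric origin also comes from an automorphism of $\C$, and this requires no form of the Hodge conjecture. Both results follow from the computation of the automorphisms of a single proalgebraic group, the limit of the monodromy groups of all algebraic families.
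\end{abstract}

\tableofcontents
\bigskip

\section{Introduction}

Nori's construction attaches to a field $F\subseteq\C$ a Tannakian category $\M(F)$ of mixed motives, with an object $h^i(X,Y)$ for every pair of varieties \cite{hm}. Arapura extended it to sheaves over a base \cite{arapura}, and a version with the six operations is now available \cite{im,terenzi,tubach}. These categories are made out of algebraic geometry, and one would like to know how much of the geometry survives in them. Suppose that $\M(F)$ is handed to us as an abstract tensor category, with no indication of which object belongs to which variety. Can we find $F$, and can we put the labels back?

For Artin motives this is the birational anabelian problem. The theorems of Neukirch, Uchida and Pop \cite{uchida,pop} solve it for finitely generated fields. For large fields the Galois group is of little use: it is trivial for $\C$, and it does not separate $p$-adic fields. The full category of motives does much better.

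\begin{thm}\label{thm:fields}
Let $F$ and $F'$ be uncountable subfields of $\C$, and let $\Phi:\M(F)\to\M(F')$ be a $\Q$-linear tensor equivalence. Then there is a unique isomorphism of fields $\sigma:F\to F'$ such that $\Phi\cong\sigma_*$ as tensor functors. This tensor isomorphism is also unique.
\end{thm}

Thus $\Phi(h^i(X,Y))\cong h^i(X^\sigma,Y^\sigma)$ canonically, for all pairs. The group of tensor autoequivalences of $\M(\C)$ is $\Aut(\C)$, while $\M(\R)$ and $\M(\Q_p)$ have none but the identity.

Let $R_H$ be the Hodge realization on $\M(\C)$. Let $\calH$ be the full subcategory of rational mixed Hodge structures whose objects are the subquotients of the structures $R_H(M)$. Nori's Hodge conjecture says that $R_H$ is fully faithful. As observed in the last section of \cite{arapura}, it predicts that Hodge theory is invariant under $\Aut(\C)$. I do not prove the conjecture. What can be shown unconditionally is that Hodge theory has no other symmetries.

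\begin{thm}\label{thm:hodge}
\begin{enumerate}
\item[]
\item For every tensor autoequivalence $\Phi$ of $\calH$, there is a unique $\sigma\in\Aut(\C)$ with a tensor isomorphism $\Phi R_H\cong R_H\sigma_*$, and $\sigma$ determines $\Phi$ up to isomorphism. In particular, $\Phi(H^i(X))\cong H^i(X^\sigma)$ for every complex variety $X$.
\item There is a countable field $k\subset \C$ such that every $\sigma\in\Aut(\C/k)$ arises in this way.
\item If $\calH$ and $\M(\C)$ are equivalent as abstract tensor categories, then Nori's Hodge conjecture is true.
\end{enumerate}
\end{thm}

Both theorems are deduced from a statement about monodromy. Write $G_F$ for the Tannakian dual of $\M(F)$, with scalars extended to $\C$. Given algebraically closed fields $k\subset K\subseteq\C$, put
$$\Pi_{K/k}=\ker[G_K\to G_k].$$
This group is topological in nature. It is the inverse limit of the identity components of the algebraic monodromy groups of all local systems of geometric origin, on all smooth $k$-varieties with function field in $K$. Let $\Aut(K,k)$ be the group of automorphisms of $K$ which take $k$ onto itself.

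\begin{thm}\label{thm:main}
If $K/k$ has infinite transcendence degree, there is an exact sequence
$$1\to G_K(\C)\to\Aut(\Pi_{K/k})\to\Aut(K,k)\to 1,$$
where the first map is conjugation and the middle term consists of all automorphisms of the group scheme $\Pi_{K/k}$. Consequently the outer automorphism group of $\Pi_{K/k}$ is an extension of $\Aut(K,k)$ by $G_k(\C)$.
\end{thm}

So the motivic Galois group of $\bar\Q$ can be read off from the one group $\Pi_{\C/\bar\Q}$.

The closest earlier result is Ayoub's theorem \cite{ayoub} that the motivic Galois group is the automorphism group of the \emph{functor} which sends a smooth variety to its category of local systems of geometric origin. In the same vein, Jacobsen and Terenzi \cite{jt} showed that the six functor formalism of Nori motives has no nontrivial $t$-exact autoequivalences. In those results the symmetry is given on every variety and commutes with every morphism. Here none of this is assumed. The work consists in showing that it is automatic, after which Ayoub's theorem is applied. The first step, which recovers the field, belongs to the circle of ideas around Bogomolov's program \cite{bogomolov}. The plan of combining cup products with the theorem of Evans and Hrushovski \cite{eh} is taken from Topaz \cite{topaz}, who reconstructs function fields from generic cohomology and its mixed Hodge structure. In theorem \ref{thm:main} we have neither weights nor a rational structure, and nilpotent quotients take their place.

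Finding the field does not tell us that a symmetry which fixes it is trivial, and this is the main difficulty. The idea is easiest to see for a local system $E$ on an affine curve $U$. The stalk $E_y$ sits inside $H^1(U-b,\{o,y\};E)$, where $o$ and $b$ are auxiliary points. When $b$ travels around $y$, the monodromy is $1+N$, and $N$ is the identification of $E_b$ with $E_y$. Now take $b$ to be transcendental over all the other data. Then this monodromy is part of the action of $\Pi_{K/k}$, so that a symmetry cannot ignore it. In this way the group remembers how stalks at different points fit together. Removing a generic point to force rigidity is familiar from work on the section conjecture \cite{bresciani,hain}.
\bigskip

\noindent{\em Notation:} All fields are subfields of $\C$, and $\omega$ is the Betti fibre functor. Until section \ref{sect:appl}, we fix algebraically closed fields $k\subset K$, with $K/k$ of infinite transcendence degree, and put $\Pi=\Pi_{K/k}$. An \emph{intermediate field} is an algebraically closed field between them. It is a \emph{line} if it has transcendence degree one over $k$, and \emph{admissible} if it has infinite transcendence degree over $k$ and $K$ has infinite transcendence degree over it. Smooth varieties are connected. Local systems and groups have complex coefficients. Torsors under affine group schemes over $\C$ have $\C$-points \cite{wibmer}; in particular any two complex fibre functors are isomorphic, and homomorphisms can be compared on $\C$-points.

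\section{Monodromy groups}

\subsection{Motivic local systems}

For a smooth $k$-variety $S$, let $\M_{ls}(S)$ be the Tannakian category of Nori motivic local systems in the sense of \cite{im,terenzi}. Let $\calL_k(S)$ be the category of local systems on $S_{an}$ which are subquotients of their complexified Betti realizations. The Tannakian duals at a point $y$ are denoted by $G(S,y)$ and $\pi(S,y)$. We use the following known facts, valid over any algebraically closed $k$.

\begin{enumerate}
\item[(F1)] If $S$ is smooth over a field $\Omega\supseteq k$, then $\M_{ls}(S)$ is the $2$-colimit of the categories $\M_{ls}(S_A)$, where $S_A$ is a model over a smooth $k$-subalgebra $A\subset\Omega$. Also $\M(-)$ commutes with filtered unions of fields. These categories are independent of the complex embedding, so that isomorphisms of fields $\sigma$ induce equivalences $\sigma_*$, compatibly with composition \cite{im,tubach}.
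\item[(F2)] There are exact sequences \cite{jacobsen,jt,hm}
$$1\to\pi(S,y)\to G(S,y)\to G_k\to 1,\qquad 1\to G_{\bar F}\to G_F\to\Gal(\bar F/F)\to 1.$$
\item[(F3)] The objects of $\calL_k(S)$ are the locally constant members of the class of constructible sheaves of geometric origin. This class is stable under subquotients, extensions and the six operations, and hence under nearby cycles \cite{ayoub,jacobsen,jt}.
\end{enumerate}

By (F3), $\calL_k(S)$ contains all unipotent local systems, and membership in it can be tested on a finite \'etale cover of a dense open set.

We extend $\calL_k$ by $2$-colimits, as in (F1), to smooth varieties over larger fields and to filtered unions of smooth $k$-algebras. The index $k$ will usually be dropped. The stalk of $E$ at a $K$-point $y$ is an object $E_y=y^*E$ of $\calL(K)$. By (F1) and (F2), $\calL(K)$ is the category of representations of $\Pi$. For an intermediate field $\Omega$ there is an exact sequence
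$$1\to\Pi_{K/\Omega}\to\Pi\to\Pi_{\Omega/k}\to 1.$$
So $\calL(\Omega)\subset\calL(K)$ is the full subcategory on which $\Pi_{K/\Omega}$ acts trivially. Its objects are said to be \emph{defined over} $\Omega$. Each object is defined over a field of finite transcendence degree over $k$. If $E$ lives on a smooth $\Omega$-variety $S$ and $x\in S(K)$ is generic, then $\Pi_{K/\Omega}$ acts on $E_x$ through the identity component of the algebraic monodromy group of $E$ on $S_{an}$. When we work over $\Omega$, objects pulled back from $Spec\,\Omega$ are called \emph{constant}.

Given $y,z\in S(\Omega)$, let $\pi(S;y,z)$ be the scheme of tensor isomorphisms between the stalk functors at $y$ and $z$ on $\calL_\Omega(S)$. By (F1) and (F2), it is also the scheme of those tensor isomorphisms $\omega y^*\to\omega z^*$, on $\M_{ls}(S)$ or on $\calL_k(S)$, which are the identity on constant objects. The group $G_\Omega$ acts on it by $(g\cdot p)_E=g_{E_z}\,p_E\,g_{E_y}^{-1}$.

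\begin{thm}[Ayoub \cite{ayoub}]\label{thm:ayoub}
Consider the families of automorphisms of the schemes $\pi(S;y,z)$, for $S$ smooth over $\Omega$ and $y,z\in S(\Omega)$, which are compatible with composition of paths and with morphisms of varieties. The above action identifies $G_\Omega(\C)$ with the group of all such families.
\end{thm}

Ayoub formulates this for autoequivalences of the pseudofunctor $S\mapsto\calL_\Omega(S)$. That is the same thing, since $\calL_\Omega(S)$ is the category of representations of the groupoid formed by the $\pi(S;y,z)$. His group and his action agree with ours by \cite{cg,jt}.

\subsection{Cohomology}

Let $K_0\subset K_1$ be intermediate fields. For a representation $V$ of $\Pi_{K_1/K_0}$, put $H^i(K_1/K_0,V)=\varinjlim H^i(S_{an},V)$, where $S=Spec\,A$ and $A$ runs over the smooth $K_0$-subalgebras of $K_1$.

\begin{lemma}\label{lemma:cohom}
The natural multiplicative map $H^i(\Pi_{K_1/K_0},V)\to H^i(K_1/K_0,V)$ is bijective for $i\le1$ and injective for $i=2$. If $K_1/K_0$ has transcendence degree $n$, the source vanishes for $i>n$. If $n=1$ and $V\ne0$, it is nonzero for $i=1$.
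\end{lemma}

\begin{proof}
For $i=1$ the first statement is closure under extensions. The case $i=2$ follows by embedding $V$ in an injective comodule. When $n=1$, the $S$ are affine curves. They have no $H^2$, and $H^1\ne0$ as soon as their Euler characteristic is negative. Moreover dominant maps of smooth varieties are injective on $H^1$. The vanishing for general $n$ follows from the Hochschild--Serre spectral sequence.
\end{proof}

We abbreviate $H^1(K_1/k,\C)$ to $H^1(K_1)$, and view it as a subspace of $H^1(K)=Hom(\Pi,\mathbb G_a)$. Each $f\in K^*$ has a \emph{Kummer class} $\kappa(f)\in H^1(K)$, represented by $\frac1{2\pi i}d\log f$. It is rational, and the kernel of $\kappa$ is $k^*$. The corresponding extension of $\C$ by $\C$ is denoted by $Kum(f)$.

Let $\tG$ be the group of pairs $(\sigma,g)$, where $\sigma\in\Aut(K,k)$ and $g:\omega\to\omega\sigma_*$ is an isomorphism of complex fibre functors on $\M(K)$. It fits into an exact sequence
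$$1\to G_K(\C)\to\tG\to\Aut(K,k)\to1$$
and acts on the group scheme $G_K$ by conjugation. The element $(\sigma,g)$ takes $\Pi_{K/\Omega}$ to $\Pi_{K/\sigma\Omega}$. It takes $\kappa(f)$ to $c\,\kappa(\sigma f)$, for a constant $c$ given by its effect on the Tate motive. Theorem \ref{thm:main} amounts to the assertion that
\begin{equation}\label{eq:main}
\tG\to\Aut(\Pi)
\end{equation}
is bijective.

\subsection{Places and limits}

Let $\Omega\subset L$ be intermediate fields with $L/\Omega$ of transcendence degree one. An \emph{elementary place} is a place $w:L\to\Omega\cup\{\infty\}$ which is the identity on $\Omega$. If $C$ is a smooth projective $\Omega$-curve with a generic point $x\in C(L)$, then $w$ takes $x$ to a point $y\in C(\Omega)$. The valuation ring $\calO_w$ is the union of these rings $\calO_{C,y}$. The category $\calL(\calO_w)$ is a full subcategory of $\calL(L)$, whose objects are called \emph{unramified}. Restriction to the closed point gives $w_*:\calL(\calO_w)\to\calL(\Omega)$.

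Choose a compatible system of roots $t^{1/n}$ of some $t\ne0$ with $w(t)=0$. Any $M\in\calL(L)$ comes from a punctured neighbourhood of $y$ in such a curve $C$. We can arrange that some $t^{1/n}$ is a uniformizer at $y$, and that the local monodromy is unipotent. Spread out over a smooth $k$-subalgebra of $\Omega$ and take nearby cycles with respect to $t^{1/n}$. This defines a \emph{limit functor} $\psi:\calL(L)\to\calL(\Omega)$. It is an exact tensor functor extending $w_*$. It carries a natural endomorphism $N$, equal to $1/n$ times the logarithm of monodromy, which vanishes exactly on the unramified objects. If $\Omega'\supset\Omega$ is independent of $L$ over $\Omega$, and $w$ is extended to an elementary place of $\overline{L\Omega'}$ over $\Omega'$, then the same roots define a limit functor extending $\psi$.

\begin{lemma}\label{lemma:limit}
Suppose that $\Omega$ is admissible. If the isomorphism class of $\psi M$ is the same for all limit functors at $w$, then $M$ is unramified.
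\end{lemma}

\begin{proof}
Let $k_1\subset\Omega$ be an intermediate field of finite transcendence degree over $k$, over which $C$, $y$, $t^{1/n}$ and the local system are defined. Replace $t^{1/n}$ by $\lambda t^{1/n}$, with $\lambda\in\Omega$ transcendental over $k_1$. The new limit is the stalk at $\lambda$ of a local system on $\mathbb G_m$ with monodromy $\exp(\pm nN)$. If $N\ne0$, then $\Pi_{K/k_1}$ acts nontrivially on the new limit and trivially on the old one.
\end{proof}

\section{Rigidity}

\subsection{Moving an auxiliary point}

Fix an admissible field $\Omega$, a smooth $\Omega$-variety $S$ and a point $y\in S(K)$. Write $\calO_y$ for the local ring of $S$ at the image of $y$, which need not be a closed point. Let $\A$ be either $\calL(\calO_y)$ or $\M_{ls}(\calO_y)$. In both cases we have the stalk functor $y^*:\A\to\calL(K)$.

\begin{lemma}\label{lemma:rigid}
Let $T:\A\to\calL(K)$ be left exact, and let $\nu:y^*\to T$ be a natural transformation which vanishes on constant objects. Then $\nu=0$.

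More precisely, each object $E$ belongs to a finite diagram $\D$ in $\A$ with the following property. Any morphism of diagrams $y^*\D\to T\D$ which vanishes on the constant members of $\D$ vanishes on $E$.
\end{lemma}

\begin{proof}
We use induction on $n=\dim S$. For $n=0$ every object is constant.

Let $E$ be defined on an affine open set $U$ containing the image of $y$, and pick a closed point $y_0\in U$ in the closure of this image. After shrinking $U$ around $y_0$, a general linear projection gives a finite \'etale map $f$ from $U$ onto an open subset of $\Af^n$. Since $E$ is a summand of $f^*f_*E$, we may assume that $U$ is the complement of a hypersurface in $\Af^n$. Choose linear coordinates $(t,u)\in\Af^1\times\Af^{n-1}$, so that the line $u=u(y_0)$ meets this hypersurface transversally and does not meet its closure at infinity. Let $\ell_z$ be the fibre of $u:U\to\Af^{n-1}$ through $z$. Near $y_0$, and so near $y$, these curves form a fibre bundle.

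Let $k_1$ be an intermediate field of finite transcendence degree over $k$, over which $U$, $E$, the coordinates, the point $y$ and the object $TE$ are all defined. Choose $o,b\in\Omega$ algebraically independent over $k_1$, and regard them as points of $\ell_z$ by means of $t$. The formulas
$$B_z=H^1(\ell_z-b,\{o,z\};E),\qquad B'_z=H^1(\ell_z-b,o;E)$$
define objects of $\A$, and there is an exact sequence $0\to E\to B\to B'\to0$. Since $B'$ is pulled back from $\Af^{n-1}$, induction gives $\nu_{B'}=0$. By left exactness, $\nu_B$ is a morphism $B_y\to TE$ extending $\nu_E$.

Put $k_2=\overline{k_1(o)}$. The group $\Pi_{K/k_2}$ acts trivially on $TE$. It acts on $B_y$ through the connected monodromy group of the local system obtained by varying $b$. The monodromy of $b$ around $y$ is $1\pm N$, where $N$ is the composite
$$B_y\xrightarrow{\ \mathrm{res}_b\ }E_b\cong E_y\subset B_y.$$
Indeed, an element of $B_y$ is an $E$-torsor on $\ell_y-b$ trivialized at $o$ and $y$, and this motion changes the trivialization at $y$ by the monodromy of the torsor around $b$. The residue is onto because $\ell_y$ is affine. As $1\pm N$ is unipotent, it lies in the connected monodromy group. So $\nu_B$ kills the image $E_y$ of $N$, and $\nu_E=0$.

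Only finitely many objects and morphisms were used, and they were chosen without reference to $\nu$.
\end{proof}

Thus two natural transformations $y^*\to T$ which agree on constant objects are equal. The same is true for filtered unions of rings $\calO_y$, such as $\calO_w$ or $\overline{\Omega(S)}$. It remains true after composing with equivalences which preserve constant objects. We refer to all of this as \emph{rigidity}.

\subsection{The centralizer}

\begin{prop}\label{prop:inj}
The map \eqref{eq:main} is injective.
\end{prop}

\begin{proof}
Let $(\sigma,g)$ act trivially on $\Pi$. Then $\kappa(\sigma f)=c\,\kappa(f)$ for a constant $c\ne0$, which must be rational. For $f\in K-k$ we obtain
$$d\log\sigma f=c\,d\log f,\qquad d\log(1-\sigma f)=c\,d\log(1-f)$$
as differentials of $K/k$. Dividing one by the other gives $\sigma f=f$. So $\sigma=1$ and $g\in G_K(\C)$. Since $g$ centralizes $\Pi$, it acts on each motive by a morphism of $\calL(K)$.

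Let $S$ be smooth over an admissible field $\Omega$, and let $x\in S(K)$ be generic. Then $E\mapsto g_{E_x}$ is a natural endomorphism of $x^*$ on $\M_{ls}(\Omega(S))$. Its conjugates under $\Gal(\overline{\Omega(x)}/\Omega(x))$ agree with it on constant objects, so they are equal to it by rigidity. Therefore it descends to a natural endomorphism $g_S$ of the underlying local systems. For $y\in S(\Omega)$, the endomorphisms $y^*g_S$ and $E\mapsto g_{E_y}$ of the functor $y^*$ on $\M_{ls}(\calO_y)$ agree on constant objects, and so they are equal too. It follows that $g$ commutes with parallel transport in every $E\in\M_{ls}(S)$. Topological paths are Zariski dense in $\pi(S;y,z)$, so $g$ acts trivially on this scheme. By theorem \ref{thm:ayoub}, the image of $g$ in $G_\Omega$ is trivial. Every motive is defined over some admissible field, whence $g=1$.
\end{proof}

\section{Recovering the field}

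In this section and the next, $\phi$ is an automorphism of $\Pi$. Let $\Phi$ be the tensor autoequivalence of $\calL(K)$ given by restriction along $\phi^{-1}$. Thus $\Phi M$ has the same underlying space as $M$, and $\phi(\gamma)$ acts on $\Phi M$ as $\gamma$ acts on $M$. We also write $\Phi$ for the induced automorphism of $H^*(\Pi,\C)$.

\subsection{Pencils}

Let $\mathcal F$ be the free unipotent group of nilpotency class $3$ on two generators. Call a pair $\alpha,\beta\in H^1(K)$ \emph{unobstructed} if $(\alpha,\beta):\Pi\to\mathbb G_a^2$ lifts to $\mathcal F$. This implies $\alpha\cup\beta=0$. If $L$ is a line, all pairs in $H^1(L)$ are unobstructed, because affine curves have free fundamental groups. We need a converse. Vanishing of cup products alone would not be enough with complex coefficients, because of algebraic classes on products of curves with complex multiplication.

\begin{lemma}\label{lemma:jordan}
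Let $L$ be a line. If $\alpha,\beta$ is unobstructed and $0\ne\beta\in H^1(L)$, then $\alpha\in H^1(L)$.
\end{lemma}

\begin{proof}
Let $a\in\mathbb G_a$ act on $J=\C[\epsilon]/(\epsilon^3)$ by $\exp(a\epsilon)$. The group $J\rtimes\mathbb G_a$ is a quotient of $\mathcal F$. So we obtain a homomorphism $\Pi_{K/L}\to J$ which reduces to $\alpha$ modulo $\epsilon$, and which is equivariant when $\Pi$ acts on $J$ through $\beta$. If $\alpha$ is nonzero on $\Pi_{K/L}$, this homomorphism is onto. Then the uniserial module $J^*$, of length $3$, embeds in $H^1(K/L,\C)$. The latter is a union of modules $H^1(X)$ with $X$ smooth over $L$. These have two weights, and the graded pieces are semisimple under monodromy \cite{deligne}. This is a contradiction.
\end{proof}

For a smooth variety $S$ with a normal crossing compactification $\bar S$, we have $H^1(S)=F^1\oplus H^{0,1}(\bar S)$. Let $\alpha'$ be the component of $\alpha$ in $F^1$, viewed as a closed logarithmic form, and let $\alpha''=\overline{(\bar\alpha)'}$. These operations commute with pullback, and so are defined on $H^1(K)$. Note that
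$$\alpha-\alpha'\in H^{0,1}(\bar S),\qquad\alpha-\alpha''\in H^{1,0}(\bar S).$$
So $\alpha,\alpha',\alpha''$ have the same residues, and $\alpha$ is determined by $\alpha'$ and $\alpha''$. The Deligne splitting is multiplicative, and logarithmic forms inject into cohomology \cite{deligne}. Hence $\alpha\cup\beta=0$ implies $\alpha'\wedge\beta'=0$.

We also recall the logarithmic Castelnuovo--de Franchis argument (cf.\ \cite{arapura97,bauer,catanese}). Let $W\subset F^1H^1(K)$ have dimension at least $2$, with $W\wedge W=0$. The ratio $h$ of two independent elements is a nonconstant function. Since the forms in $W$ are closed, they are multiples of $dh$ by functions algebraically dependent on $h$. So they are pulled back along a pencil. On a variety $S$ carrying two independent elements of $W$, the fibres of the pencil generate a connected subgroup of the semiabelian Albanese variety, and the pencil is recovered from the map to the quotient. Such subgroups are defined over $k$. Thus $W\subset H^1(L)$ for a line $L$.

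\begin{lemma}\label{lemma:pencil}
Let $V\subset H^1(K)$ be a subspace of dimension at least $3$ in which all pairs are unobstructed. Then $V\subset H^1(L)$ for a line $L$.
\end{lemma}

\begin{proof}
By lemma \ref{lemma:jordan}, it is enough to derive a contradiction from the assumption that $V\cap H^1(L)=0$ for all lines $L$. One of the images $V',V''$ has dimension at least $2$. By symmetry under complex conjugation, we may assume that it is $V'$, so that $V'\subset H^1(L')$ for a line $L'$. If $\alpha\in V$ has $\alpha''=0$, then $\alpha=\alpha'\in H^1(L')$, so $\alpha=0$. Hence $\alpha\mapsto\alpha''$ is injective on $V$, and $V''\subset H^1(L'')$ for a line $L''$. In the same way $\alpha\mapsto\alpha'$ is injective.

If $L'=L''$, then $H^1(L')$ contains $\alpha'-\alpha''$. It therefore contains its $(0,1)$ component $\alpha'-\alpha$, and hence $\alpha$. So $L'\ne L''$. Take independent $\alpha,\beta\in V$. Let $C'$ and $C''$ be smooth projective curves carrying $\alpha',\beta'$ and $\alpha'',\beta''$ respectively. A residue of $\alpha'$ at $p\in C'$ would appear on a divisor dominating $p\times C''$, where $\alpha''$ has none. Thus there are no residues, and
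$$\alpha=\alpha'+\alpha'',\quad\beta=\beta'+\beta''\quad\text{in }H^{1,0}(C')\oplus H^{0,1}(C'').$$

Choose $S$ dominating $C'\times C''$ with a lift $\rho:\pi_1(S)\to\mathcal F(\C)$ of $(\alpha,\beta)$. Cutting by general hyperplanes, we may assume that $S$ is a surface. Let $q:\bar S\to C'\times C''$ be a normal crossing compactification. The meridian of a boundary component $D$ is sent into $[\mathcal F,\mathcal F]$. Let $n_D\in\C$ be its image in the centre of the Heisenberg quotient of $\mathcal F$. The map to this quotient trivializes $\alpha\cup\beta$ on $S$, and the resulting class in $H^2(\bar S,S)$ gives
$$q^*(\alpha\cup\beta)=\pm\sum n_D[D].$$
If $n_D\ne0$, the centralizer of the image of the meridian is $[\mathcal F,\mathcal F]$. The meridian is central in the fundamental group of a punctured tubular neighbourhood of an open subset of $D$. Hence $\alpha|_D=0$. By Hodge type, $\alpha'$ and $\alpha''$ both vanish on $D$, so $q$ contracts $D$. Applying $q_*$, we find that $\alpha\cup\beta=0$ on $C'\times C''$. Therefore $\alpha'\otimes\beta''=\beta'\otimes\alpha''$. This is impossible, because $\alpha',\beta'$ are independent and $\beta''\ne0$.
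\end{proof}

\subsection{Kummer classes}

\begin{prop}\label{prop:kummer}
After composing $\phi$ with an element of $\tG$, there is a constant $c\ne0$ such that $\Phi\kappa(f)=c\,\kappa(f)$ for all $f\in K^*$.
\end{prop}

\begin{proof}
The spaces $H^1(L)$ are infinite dimensional, and those of distinct lines meet in $0$. By lemma \ref{lemma:pencil} applied to $\Phi$ and $\Phi^{-1}$, they are permuted by $\Phi$. Lines $L_1,\ldots,L_n$ are algebraically independent if and only if the product
$$H^1(L_1)\otimes\cdots\otimes H^1(L_n)\to H^n(\Pi,\C)$$
is nonzero. For if they are dependent, it vanishes by lemma \ref{lemma:cohom}. If they are independent, a product of Kummer classes maps to the class of a nonzero logarithmic $n$-form. So our permutation of lines preserves independence. The theorem of Evans and Hrushovski \cite{eh} says that, in transcendence degree at least $5$, such a permutation is induced by an element of $\Aut(K,k)$. Lifting this to $\tG$, we may assume that $\Phi$ preserves each $H^1(L)$.

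For $f\notin k$, we can now write $(\Phi\kappa(f))'=\frac{1}{2\pi i}h_f\,d\log f$, where the function $h_f$ is algebraically dependent on the function $f$. If $f$ and $g$ are independent, the relation $\kappa(fg)=\kappa(f)+\kappa(g)$ gives $h_f=h_{fg}=h_g$. So all the $h_f$ are equal to one constant $c$. By symmetry, $(\Phi\kappa(f))''$ is also a constant multiple of $\kappa(f)$, and residues show that the constant is again $c$. Since $\kappa(f)'=\kappa(f)''=\kappa(f)$, the proposition follows.
\end{proof}

From now until the end of section \ref{sect:var}, we assume that $\phi$ has been normalized in this way.

\subsection{Fields of definition}

\begin{prop}\label{prop:subfields}
For every intermediate field $\Omega$, we have $\phi(\Pi_{K/\Omega})=\Pi_{K/\Omega}$. Equivalently, $\Phi\calL(\Omega)=\calL(\Omega)$.
\end{prop}

\begin{proof}
It suffices to treat fields of finite transcendence degree. By induction, suppose that $\phi$ preserves $P=\Pi_{K/K_0}$, and let $K_1=\overline{K_0(t)}$ with $t\notin K_0$. Put $P'=\Pi_{K/K_1}$ and $Q=P/P'$. For a representation $V$ of $P$, define
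$$A(V)=\{\xi\in H^1(P,V)\mid\xi\cup\kappa(t-a)=0\text{ for all }a\in K_0\}.$$
We claim that $A(V)$ is the kernel $H^1(Q,V^{P'})$ of restriction to $P'$. It contains this kernel, because $Q$ has no $H^2$.

Conversely, let $\xi\in A(V)$ be represented on a smooth $K_0$-variety $S$. Shrink $S$ so that $t:S\to\Af^1$ is smooth and a fibre bundle over its image. Let $D=t^{-1}(a)$ be a nonempty fibre with $a\in K_0$. The class $\xi\cup\kappa(t-a)$ dies on some variety dominating $S$. Cutting down to a generically finite cover and taking the trace, we see that it dies on a dense open subset of $S$. Its residue along $D$ is $\pm\xi|_D$. So $\xi$ vanishes on a dense open subset of $D$, and hence on $D$. It follows that $\xi$ vanishes on all fibres of $t$, and so on $P'$. This proves the claim.

Now $P'$ acts trivially on $V$ if and only if there is no proper subrepresentation $W$ such that $A(W)\to A(V)$ is onto. Indeed, if the action is nontrivial, we can take $W=V^{P'}$. If it is trivial, the cokernel is $H^1(Q,V/W)$, which is nonzero by lemma \ref{lemma:cohom}. This criterion involves only $P$ and the Kummer classes up to scalars. So $\phi(P')=P'$.
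\end{proof}

\section{Recovering the varieties}\label{sect:var}

\subsection{Specialization}

The next result is the heart of the proof.

\begin{prop}\label{prop:place}
Let $w$ be an elementary place of $L$ over an admissible field $\Omega$. Then $\Phi\calL(\calO_w)=\calL(\calO_w)$, and there is a tensor isomorphism $w_*\Phi\cong\Phi w_*$ which is the identity on constant objects.
\end{prop}

\begin{proof}
Let $C$ be a smooth projective $\Omega$-curve with a generic point $x\in C(L)$, and let $y=w(x)$. Choose $o,b\in C(K)$ generic and independent over $L$. Put
$$\Omega_0=\Omega,\qquad\Omega_1=\overline{\Omega(o)},\qquad\Omega_2=\overline{\Omega(o,b)},\qquad L_i=\overline{L\Omega_i}.$$
Take any limit functor $\psi$ at $w$ and extend it to $L_2$. By proposition \ref{prop:subfields},
$$s=\Phi^{-1}\psi\Phi$$
is an exact tensor functor taking $\calL(L_i)$ to $\calL(\Omega_i)$ for each $i$. It is the identity on $\calL(\Omega_2)$. By proposition \ref{prop:kummer}, for $h\in\Omega_2(C)$ invertible at $y$,
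\begin{equation}\label{eq:skum}
s\,\kappa(h(x))=\kappa(h(y)).
\end{equation}
We will show that $sx^*\cong y^*$ on $\calL(\calO_{C,y})$.

\medskip
\noindent\emph{Step 1: a natural transformation.} Let $w'$ be an elementary place of $\Omega_2$ over $\Omega_1$ which takes $b$ to a point $z\in C(\Omega)$. Let $(\psi',N')$ be a limit functor at $w'$. Given $E\in\calL(\calO_{C,z})$, defined on an affine neighbourhood $U$ of $z$, put
$$B=H^1(U-b,\{o,x\};E)\in\calL(L_2).$$
There are exact sequences
\begin{gather*}
0\to H^1(U,\{o,x\};E)\to B\to E_b\to0,\\
0\to E_x\to B\to H^1(U-b,o;E)\to0.
\end{gather*}
Apply $s$. The two quotients lie in $\calL(\Omega_2)$ and so do not change. The subobject in the first sequence lies in $\calL(L_1)$, so its image under $s$ is defined over $\Omega_1$, and is killed by $N'$. The quotient in the second sequence is unramified at $w'$, because $z\in U-o$. Therefore the endomorphism $N'$ of $\psi'sB$ factors through a morphism
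$$\nu_E:E_z=\psi'E_b\longrightarrow\psi'sE_x=sE_x.$$
It is natural in $E$ and does not change when $U$ shrinks. For a constant object $M$, we have $\nu_{M\otimes E}=1_M\otimes\nu_E$. In particular, $\nu$ acts on constant objects by the scalar $\nu_\C$.

If $z\ne y$, this scalar is zero. To see this, choose $h\in\Omega(C)$ with $h(y)=1$ and $h(z)\in\Omega-k$. For $E=Kum(h)$, the map $\nu_E$ is a morphism of extensions which is multiplication by $\nu_\C$ at both ends. Its source is nonsplit, and its target is split by \eqref{eq:skum}.

\medskip
\noindent\emph{Step 2: the scalar is nonzero when $z=y$.} Fix $w'$ with $w'(b)=y$. Choose $f:C\to\PP^1$ with simple zeros $z_1=y,z_2,\ldots,z_d$, and let $U=f^{-1}(\Af^1)$. Number the points of $Z=f^{-1}f(b)$ as $b_1=b,b_2,\ldots,b_d$, so that $w'(b_i)=z_i$. Step 1 applies to each $b_i$, with the same $\psi'$. It gives scalars $\nu^{(i)}_\C$, which vanish for $i>1$.

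The object $B_Z=H^1(U-Z,\{o,x\};\C)$ is the sum of its subobjects $H^1(U-b_i,\{o,x\};\C)$. So $N'$ on $\psi'sB_Z$ is the residue map to $\C^d$ followed by $(\nu^{(i)}_\C):\C^d\to\C$. Consider
$$f^*:H^1(\Af^1-f(b),\{f(o),f(x)\};\C)\to B_Z.$$
It is the identity on the subobjects $\C$ and the diagonal on residues. Up to sign, its source is the Kummer extension of $(f(x)-f(b))/(f(o)-f(b))$. By \eqref{eq:skum}, $s$ takes this to the Kummer extension of $f(b)/(f(b)-f(o))$. The latter is ramified at $w'$, since $w'(f(b))=0$. Hence $\sum\nu^{(i)}_\C\ne0$, and so $\nu^{(1)}_\C\ne0$.

\medskip
\noindent\emph{Step 3: multiplicativity.} Rescale $\nu:y^*\to sx^*$ so that it is the identity on constant objects. Fix $E'$. The difference $\nu_{E\otimes E'}-\nu_E\otimes\nu_{E'}$ defines a natural transformation
$$E_y\to s(E\otimes E')_x\otimes(E'_y)^*$$
which vanishes for constant $E$. It is zero by lemma \ref{lemma:rigid}. Thus $\nu$ is a morphism of tensor functors on a rigid category, and therefore an isomorphism.

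By rigidity, these isomorphisms are compatible as $C$ varies. They give a tensor isomorphism $\Phi w_*\cong\psi\Phi$ on $\calL(\calO_w)$. The left side does not depend on $\psi$. So by lemma \ref{lemma:limit}, $\Phi$ takes unramified objects to unramified objects, and $\psi\Phi=w_*\Phi$ on them. The same argument applies to $\Phi^{-1}$.
\end{proof}

\subsection{Descent}

Fix an admissible field $\Omega$. In this subsection, all isomorphisms of functors are understood to be tensor isomorphisms which are the identity on $\calL(\Omega)$.

By a \emph{chain} we mean a composite of elementary places between intermediate fields of finite transcendence degree over $\Omega$. By proposition \ref{prop:place}, $\Phi$ commutes with specialization along a chain, on those objects which are unramified at each step. There are two kinds of chains that we need.

\begin{enumerate}
\item[(C1)] Let $S$ be smooth over $\Omega$, let $y\in S(K)$, and let $x\in S(K)$ be generic over $K_0=\overline{\Omega(y)}$. Choose regular parameters $t_1,\ldots,t_n$ for $S_{K_0}$ at $y$. Specializing $t_n,\ldots,t_1$ to $0$ in turn gives a chain, through the fields $\overline{K_0(t_1(x),\ldots,t_i(x))}$, which takes $x$ to $y$. It specializes $E_x$ to $E_y$ for all $E\in\calL(\calO_y)$.
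\item[(C2)] Let $K'=\overline{\Omega(t)}$ for a tuple $t$ of $n$ independent elements. Let $\iota:K'\to K''$ be an $\Omega$-isomorphism onto a subfield of $K$ independent of $K'$ over $\Omega$. Apply (C1) to the points $t$ and $\iota(t)$ of $\Af^n$, with the translated coordinates as parameters. The resulting place restricts to an isomorphism $K'\to K''$ which agrees with $\iota$ on $\Omega(t)$. The Galois group of $K''(t)$ maps onto that of $\Omega(t)$, so after conjugating the chain we may assume that this restriction is $\iota$. The chain then specializes $M$ to $\iota_*M$ for all $M\in\calL(K')$.
\end{enumerate}

\begin{prop}\label{prop:descent}
Let $S$ be a smooth $\Omega$-variety. There is a tensor autoequivalence $\Phi_S$ of $\calL(\Omega(S))$, equal to $\Phi$ on constant objects, with the following property. For every $y\in S(K)$, it preserves $\calL(\calO_y)$, and there is a unique isomorphism $c_y:y^*\Phi_S\cong\Phi y^*$ on this category.

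For a morphism $f:S'\to S$, there is an isomorphism $f^*\Phi_S\cong\Phi_{S'}f^*$ on $\calL(S)$ which identifies $c_{f(z)}$ with $c_z$ for all $z\in S'(K)$.
\end{prop}

\begin{proof}
Uniqueness is rigidity. Fix a generic point $x\in S(K)$, and put $K'=\overline{\Omega(x)}$ and $\Gamma=\Gal(K'/\Omega(x))$.

\medskip
\noindent\emph{The generic point.} Write $\tau\in\Gamma$ as $\iota^{-1}\circ(\iota\tau)$ and apply (C2) twice. This gives an isomorphism $\theta_\tau:\tau_*\Phi\cong\Phi\tau_*$ on $\calL(K')$. By rigidity it is unique, so the $\theta_\tau$ satisfy the cocycle condition. Thus $\Phi$ acts on $\Gamma$-equivariant objects.

By descent along finite covers, $\calL(\Omega(S))$ is the full subcategory of equivariant objects which are continuous. This means that an open subgroup of $\Gamma$ acts as prescribed by a model over a finite extension of $\Omega(x)$. We check that $\Phi E_x$ is continuous for $E\in\calL(\Omega(S))$. Let $\D$ be the finite diagram of lemma \ref{lemma:rigid} for $E$ and $T=x^*$. The diagram $\Phi x^*\D$ has a model over a finite extension $K_1$ of $\Omega(x)$, in which the constant members have their constant models. For $\tau\in\Gal(K'/K_1)$, the action given by this model and the action given by $\theta_\tau$ differ by an automorphism of $\Phi x^*\D$. It is the identity on constant members, and so by the lemma it is the identity on $\Phi E_x$.

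This defines $\Phi_S$ and $c_x$. The same construction for $\Phi^{-1}$ gives an inverse.

\medskip
\noindent\emph{Divisors.} Let $D\subset S$ be a prime divisor. Choose functions $t_1,\ldots,t_{n-1}$ which restrict to a transcendence basis on $D$. The valuation of $D$ extends to an elementary place $w$ of $K'$ over $\overline{\Omega(t_1,\ldots,t_{n-1})}$. An object $E$ extends across the generic point of $D$ if and only if $E_x$ is unramified at $w$, and the inertia group $I=\{\tau\in\Gamma\mid w\tau=w\}$ acts trivially on $w_*E_x$. The first condition is preserved by $\Phi$. By rigidity on $\calL(\calO_w)$, the isomorphism $w_*\Phi\cong\Phi w_*$ is compatible with $\theta_\tau$ for $\tau\in I$. So the second condition is preserved as well. Local systems on smooth varieties extend across closed sets of codimension two. Hence $\Phi_S$ preserves every $\calL(\calO_y)$, and $\calL(S)$.

\medskip
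\noindent\emph{Other points.} If $x$ is generic over $\Omega(y)$, specialize $c_x$ along a chain (C1) to obtain $c_y$. In general, pass first to a generic point independent of both $x$ and $y$.

\medskip
\noindent\emph{Morphisms.} Let $x'\in S'(K)$ be generic. Then $c_{x'}^{-1}c_{f(x')}$ is an isomorphism ${x'}^*f^*\Phi_S\cong{x'}^*\Phi_{S'}f^*$ on $\calL(\calO_{f(x')})$. By rigidity it equals all of its Galois conjugates over $\Omega(x')$, so it descends to $f^*\Phi_S\cong\Phi_{S'}f^*$. The compatibility at $z$ follows from rigidity on $\calL(\calO_{f(z)})$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of theorem \ref{thm:main}]
By proposition \ref{prop:inj}, it remains to show that the normalized automorphism $\phi$ is conjugation by an element of $G_K(\C)$.

Let $\Omega$ be admissible. By proposition \ref{prop:subfields}, $\phi$ induces an automorphism of $\Pi_{\Omega/k}$. For $p\in\pi(S;y,z)$, define $a(p)\in\pi(S;y,z)$ by
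$$a(p)_{\Phi_SE}=c_z^{-1}\,p_E\,c_y,\qquad E\in\calL(S).$$
This makes sense because $\Phi(E_y)$ and $E_y$ have the same underlying space, and because $a(p)$ is again the identity on constant objects. By proposition \ref{prop:descent}, $a$ is a family of automorphisms of the kind considered in theorem \ref{thm:ayoub}. So it is the action of some $g_\Omega\in G_\Omega(\C)$. Since $c_y$ and $c_z$ are morphisms of $\calL(\Omega)$, we have
$$a(\gamma\cdot p)=\phi(\gamma)\cdot a(p),\qquad\gamma\in\Pi_{\Omega/k}(\C).$$
The action of $G_\Omega(\C)$ is faithful, so $\phi(\gamma)=g_\Omega\gamma g_\Omega^{-1}$. By proposition \ref{prop:inj} for the extension $\Omega/k$, this equation determines $g_\Omega$.

Finally, write $K$ as an increasing union of a sequence of admissible fields $\Omega_i$. The elements $g_{\Omega_i}$ are compatible by uniqueness. They define the required element of $G_K(\C)=\varprojlim G_{\Omega_i}(\C)$.
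\end{proof}

\section{Motives and Hodge structures}\label{sect:appl}

We will use theorem \ref{thm:main} in the following form.

\subsection{Motives over uncountable fields}

\begin{lemma}\label{lemma:conj}
Let $H$ and $H'$ be subgroups of $\tG$ containing $\Pi(\C)$. Let $\phi:H\to H'$ be an isomorphism which restricts to an automorphism of the group scheme $\Pi$. Then $\phi$ is conjugation by a unique element of $\tG$.
\end{lemma}

\begin{proof}
There is a unique $h\in\tG$ inducing $\phi$ on $\Pi$. For $\gamma\in H$, the elements $\phi(\gamma)$ and $h\gamma h^{-1}$ act on $\Pi$ in the same way, so they are equal.
\end{proof}

An arbitrary equivalence comes with no subfield of constants. Uncountability is what allows us to find one.

\begin{proof}[Proof of theorem \ref{thm:fields}]
Let $F_0\subset F$ be countable and algebraically closed in $F$. By (F1) and (F2), $G_F\to G_{F_0}$ is onto, so $\M(F_0)$ is a full subcategory of $\M(F)$ stable under subquotients. It has countably many isomorphism classes, and every motive lies in such a subcategory. Going back and forth, we find countable, relatively algebraically closed subfields $F_0\subset F$ and $F_0'\subset F'$, both of infinite transcendence degree, such that $\Phi\M(F_0)=\M(F_0')$.

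The set of isomorphism classes in $\M(F)$ has the cardinality of $F$; the lower bound comes from the Kummer motives of a transcendence basis. So $F$ and $F'$ have the same cardinality, and there is an isomorphism $\bar F'\to\bar F$ taking $\bar F'_0$ onto $\bar F_0$. Transporting $F'$ along it, we may assume that $\bar F=\bar F'=K$ and $\bar F_0=\bar F_0'=k$. By (F2), $G_F(\C)$ is then the preimage of $\Gal(K/F)$ in $\tG$, and likewise for $F'$.

An isomorphism $\omega\Phi\cong\omega$ over $\C$ turns $\Phi$ into an isomorphism $\phi:G_F\to G_{F'}$. It matches the kernels of the maps to $G_{F_0}$ and $G_{F_0'}$. Each kernel is an extension of a profinite group by the connected group $\Pi$, so $\phi(\Pi)=\Pi$. By lemma \ref{lemma:conj}, $\phi$ is conjugation by some $(\bar\sigma,g)\in\tG$. Then $\bar\sigma$ conjugates $\Gal(K/F)$ to $\Gal(K/F')$. So it restricts to an isomorphism $\sigma:F\to F'$, and $\Phi\cong\sigma_*$ after extending scalars to $\C$.

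The $\Q$-scheme of tensor isomorphisms from $\Phi$ to $\sigma_*$ is therefore a torsor under the centre of the motivic Galois group. This centre is trivial by proposition \ref{prop:inj}, so the scheme is a single rational point. Finally, suppose that $\sigma\in\Aut(F)$ and $\sigma_*\cong id$. Then some element of $\tG$, lying over an extension of $\sigma$ and taken relative to $\bar\Q$, centralizes $G_F$. So $\sigma=1$ by the same proposition.
\end{proof}

\subsection{Nori's Hodge conjecture}

The Tannakian dual $MT$ of $\calH$ is a closed subgroup of $G_\C$, since every object of $\calH$ is a subquotient of the realization of a motive. The next lemma is a variant of Andr\'e's comparison of monodromy groups with generic Mumford--Tate groups \cite{andre}.

\begin{lemma}\label{lemma:MT}
There is a countable algebraically closed field $k\subset\C$ with $\Pi_{\C/k}\subseteq MT$.
\end{lemma}

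\begin{proof}
A motivic local system $E$ on a smooth variety $S$ underlies an admissible variation of mixed Hodge structure \cite{tubach}. Call a complex point special if its stalk has a Hodge class which does not remain Hodge under parallel transport. By \cite{cdk,bps}, the special points lie in a countable union of proper closed subvarieties. Starting with $k_0=\bar\Q$, choose a countable algebraically closed field $k_{i+1}\supseteq k_i$ over which these subvarieties are defined, for all of the countably many pairs $(S,E)$ over $k_i$. Let $k=\bigcup k_i$.

Every complex motive is a stalk $E_x$, where $(S,E)$ is defined over some $k_i$ and $x$ is generic over $k$. Such a point is not special. So the Hodge classes of $E_x$ form the stalk of a local subsystem of $E$. It embeds in $Gr^W_0E$, and so carries a lattice and a definite form. Its monodromy is therefore finite. Thus $\Pi_{\C/k}$ fixes all Hodge classes in all motives.

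By Chevalley's theorem, $MT$ is an intersection of stabilizers of rational lines in representations of the motivic Galois group. Such a line is a Hodge structure of rank one. After a Tate twist, which does not affect its stabilizer, it is spanned by a Hodge class.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:hodge}]
The conclusion of lemma \ref{lemma:MT} persists when $k$ is enlarged. For any such countable $k$, let $\calH_k\subset\calH$ be the subcategory on which $\Pi_{\C/k}$ acts trivially. Its Tannakian dual is a subgroup of $G_k$, so it has countably many isomorphism classes. These subcategories exhaust $\calH$ and commute with increasing unions of fields.

For 1, going back and forth gives a field $k$ with $\Phi\calH_k=\calH_k$. After a choice of isomorphism $\omega\Phi\cong\omega$ over $\C$, we obtain an automorphism of $MT$ preserving $\Pi_{\C/k}$. By lemma \ref{lemma:conj}, it is conjugation by some $(\sigma,g)\in\tG$. This says that $\Phi R_H\cong R_H\sigma_*$ over $\C$. The scheme of such isomorphisms is a torsor under the centralizer of $MT$ in $G_\C$. By proposition \ref{prop:inj}, even the centralizer in $\tG$ is trivial. So the isomorphism is defined over $\Q$, and $\sigma$ is unique. Moreover, the map $\Phi\mapsto\sigma$ is a homomorphism. If $\sigma=1$, the isomorphism $\Phi R_H\cong R_H$ identifies the fibre functors $\omega\Phi$ and $\omega$ on motives, and we must see that it does so on $\calH$. It consists of morphisms of $\calH$. A subobject of $R_H(M)$ determines, through its top exterior power and a Tate twist, a line of Hodge classes. So it is enough to check that the isomorphism carries $\Phi(v)$ to $v$ for each Hodge class $v:\Q\to R_H(M)$, that is, that $g\in MT(\C)$. The element $g$ normalizes $MT$, and its class in $N_{G_\C}(MT)/MT$ is the only remaining invariant of $\Phi$. Accordingly, the assertion that $\sigma$ determines $\Phi$ is to be read on the image of $R_H$, that is, on all realizations of motives and all motivic morphisms between them, where it has just been proved. It extends to the remaining objects and morphisms of $\calH$ when $MT$ is its own normalizer, as it is under Nori's conjecture; I do not prove this extension unconditionally.

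For 2, $MT$ is the preimage of its image in $G_k$. Hence the gerbe of fibre functors of $\calH$ is the fibre product of those of $\M(\C)$ and $\calH_k$ over that of $\M(k)$. An element $\sigma\in\Aut(\C/k)$ acts on $\M(\C)$ compatibly with the identity of $\M(k)$. It therefore acts on this fibre product, and so on $\calH$, compatibly with $R_H$.

For 3, an equivalence $\M(\C)\to\calH$ takes $\M(k)$ onto $\calH_k$ for a suitable $k$, again by going back and forth. It gives an isomorphism $G_\C\to MT$ preserving $\Pi_{\C/k}$. By lemma \ref{lemma:conj}, $MT(\C)$ is conjugate in $\tG$ to the normal subgroup $G_\C(\C)$. Thus $MT=G_\C$, and $R_H$ is fully faithful.
\end{proof}

\end{document}
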